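\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,geometry}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{Rq}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Blow-up for the generalized ZK equations]{Negative energy solutions of the critical and supercritical Zakharov--Kuznetsov equations blow up in finite or infinite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the focusing generalized Zakharov--Kuznetsov equations in dimension two with an integer power $p\ge3$, and in dimension three with $p=3$. We prove that every $H^1$ solution with negative energy blows up in finite or infinite time. No smallness, symmetry or decay is assumed. In the supercritical cases we reach the sharp threshold given by the ground state. The proof rests on a Liouville theorem for large data: a compact family of non dispersive solutions moving to the right contains a solitary wave.
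\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem and known results}

We study the generalized Zakharov--Kuznetsov equations
\begin{equation}\tag{gZK}
\partial_tu+\partial_x(\Delta u+u^p)=0,\qquad u(0)=u_0\in H^1(\RR^d),
\end{equation}
where $u$ is real valued and $X=(x,y)\in\RR\times\RR^{d-1}$. Throughout the paper, $p$ is an integer and
\[
d=2,\ p\ge3,\qquad\text{or}\qquad d=3,\ p=3 .
\]
The Cauchy problem is locally well-posed in $H^1$ (see \cite{LP1,LP2,RV} for $d=2$ and \cite{G} for $d=3$), and the flow conserves
\begin{itemize}
\item the mass $M(u)=\int u^2$,
\item the energy $E(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int u^{p+1}$.
\end{itemize}
The scaling $u\mapsto\lambda^{\frac2{p-1}}u(\lambda^3t,\lambda X)$ preserves the $\dot H^{s_c}$ norm, where $s_c=\frac d2-\frac2{p-1}$. The case $(d,p)=(2,3)$ is $L^2$-critical. The other cases are $L^2$-supercritical, and there we set $\sigma=(1-s_c)/s_c$.

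A \emph{solitary wave} is a solution $\varphi(x-ct,y)$ with $c>0$ and $\Delta\varphi+\varphi^p=c\varphi$. We denote by $Q$ the positive radial profile with $c=1$. It optimizes the Gagliardo--Nirenberg inequality \cite{W}.

For the nonlinear Schr\"odinger equation, the virial identity shows that negative energy and finite variance force blow-up. This argument is not available for equations of Korteweg--de Vries type. For the critical gKdV equation, Merle \cite{M} proved blow-up in finite or infinite time for negative energy data whose mass is close to that of the soliton. The corresponding result for (gZK) is the following.

\begin{theorem}[Farah, Holmer, Roudenko and Yang \cite{FHRY}]\label{known}
Let $(d,p)=(2,3)$. There exists $\alpha>0$ such that, if $E(u_0)<0$ and $M(u_0)\le M(Q)+\alpha$, the solution blows up in finite or infinite time.
\end{theorem}

The dynamics near $Q$ in this case, including finite time blow-up for decaying data, is described in \cite{CLY,BGMY}. These works are perturbative and use spectral properties that were checked numerically. In the supercritical case with $d=2$, the ground state is orbitally unstable \cite{FHR}. Moreover, solutions are global and bounded when the first inequality of \eqref{threshold} below holds and the second is reversed \cite{FLP}. Blow-up for large data is conjectured on the basis of simulations \cite{KRS}. To our knowledge it has remained open in the critical case, and no unbounded $H^1$ solution was known in the supercritical cases.

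\subsection{Main results}

Our first result removes the restriction on the mass from Theorem \ref{known} and covers the supercritical equations.

\begin{theorem}[Blow-up]\label{blowup}
Let $u_0\in H^1(\RR^d)$, and let $[0,T^*)$ be the maximal forward interval of existence of the solution $u$. Assume that $E(u_0)<0$, or that $s_c>0$ and
\begin{equation}\label{threshold}
E(u_0)M(u_0)^\sigma<E(Q)M(Q)^\sigma,\qquad
\|\nabla u_0\|_{L^2}^2M(u_0)^\sigma>\|\nabla Q\|_{L^2}^2M(Q)^\sigma .
\end{equation}
Then
\[
\limsup_{t\to T^*}\|\nabla u(t)\|_{L^2}=+\infty .
\]
\end{theorem}

\begin{Rq}
The same holds for negative times, by the symmetry $u(t,X)\mapsto u(-t,-X)$. The theorem applies to $u_0=\lambda Q$ for every $\lambda>1$. If the second inequality in \eqref{threshold} is reversed, the Gagliardo--Nirenberg inequality bounds the solution. The dichotomy below the ground state is therefore sharp.
\end{Rq}

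Theorem \ref{blowup} follows from a rigidity property. Set
\[
J(\varphi)=\int\Big(\frac{2p}{p+1}\varphi^{p+1}-3\varphi_x^2-|\nabla_y\varphi|^2\Big).
\]
Formally, $J(u)=\frac d{dt}\int xu^2$.

\begin{definition}\label{family}
A non empty set $\cK\subset H^1\setminus\{0\}$ is a \emph{non dispersive family moving to the right} if:
\begin{enumerate}
\item $\cK$ is bounded in $H^1$, its elements generate global solutions, and it is invariant under the flow and under translations;
\item every sequence in $\cK$ has a subsequence which, after translations, converges in $L^2$ to an element of $\cK$;
\item $\inf_{\cK}J>0$.
\end{enumerate}
\end{definition}

\begin{theorem}[Liouville property for large data]\label{liouville}
Every non dispersive family moving to the right contains the profile of a solitary wave.
\end{theorem}

Rigidity results for Zakharov--Kuznetsov equations were previously obtained near $Q$, see \cite{CMPS,FHRY}. Theorem \ref{liouville} assumes no such proximity. Its analogue for $d=1$ is false, because of the breathers of the modified KdV equation.

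\subsection{Comments}

Our starting point is the idea of Friederich \cite{F}, who builds on Martel and Merle \cite{MM} and on Laurent and Martel \cite{LM}. A solution that is localized on one side of a ray with positive speed decays exponentially there, since a monotonicity formula can be integrated from infinite time. Rigidity is then deduced from this decay. We use the idea in two ways. It first gives exponential decay and smoothness, with the oblique half-spaces of \cite{CMPS}. Later we select a solution that stays behind a ray for all times, and this one-sided information is what removes the last singularity in the argument.

In \cite{F}, rigidity comes from asymptotic stability or from integrability. We have neither, and we use the transverse variable instead. Exponential decay makes the Laplace transform of the solution holomorphic in a tube. The obstruction to faster decay is carried by the complex level sets of the dispersion relation, and it must vanish on those which enter the tube. This principle goes back to Rellich; see Kuchment and Vainberg \cite{KV} for its use in excluding embedded eigenvalues. Here it has to be applied to solutions with no periodicity in time, whose center may wander around its mean trajectory.

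We also use the change of variables of Gr\"unrock and Herr \cite{GH}, and a classical argument of Hartogs (compare \cite{HT}). Our uniqueness estimate is in the spirit of the Carleman estimates of \cite{KPV,BIM}. Extracting a compact solution from a bounded one follows Merle \cite{M}, and Holmer and Roudenko \cite{HR}.

We do not prove that $T^*$ is finite, nor that the upper limit is a limit when $T^*=+\infty$. The three-dimensional quartic equation is not treated.

Section \ref{sec:decay} establishes decay and smoothness. Section \ref{sec:linear} contains a uniqueness theorem for a linear equation. Theorems \ref{liouville} and \ref{blowup} are proved in Sections \ref{sec:liouville} and \ref{sec:blowup}. Two lemmas of complex analysis are postponed to the Appendix.

\section{Decay and regularity in a non dispersive family}\label{sec:decay}

We use the local theory of \cite{LP1,LP2,RV,G} in the following form. For data bounded in $H^1$ there is a common existence time, the solution is unique and bounded in a resolution space, and it depends continuously on the data. For $d=3$ that space is the Bourgain space $X^{1,b}$ with $b>\frac12$.

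A standard consequence is that the flow is continuous for the weak $H^1$ topology on bounded sets. Indeed, a weak limit of solutions solves the equation by local compactness, it keeps the bounds of the resolution space, and uniqueness applies.

For a smooth weight $\psi$ that is bounded together with its derivatives, a regularization gives
\begin{equation}\label{kato}
\frac d{dt}\int\psi u^2=-\int\big(\psi_x|\nabla u|^2+2u_x\nabla\psi\cdot\nabla u\big)+\int(\Delta\psi_x)u^2+\frac{2p}{p+1}\int\psi_xu^{p+1}.
\end{equation}

\begin{proposition}\label{decay}
Let $\cK$ be as in Definition \ref{family}. There exist $\kappa>0$ and constants $C_\alpha$ such that every solution $u$ with values in $\cK$ satisfies, for all multi-indices $\alpha$,
\begin{equation}\label{expdecay}
|\partial^\alpha u(t,X)|\le C_\alpha e^{-\kappa|X-z(t)|},\qquad z(t)=\frac1{M(u)}\int Xu^2(t,X)\,dX .
\end{equation}
\end{proposition}

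\begin{proof}
All constants are uniform on $\cK$. For the moment, $z(t)$ is any center such that the functions $u(t,\cdot+z(t))$ lie in a fixed compact subset of $L^2\setminus\{0\}$. They are then also precompact in $L^{p+1}$ and in $L^{2(p-1)}$. As $u_t$ is bounded in $H^{-2}$, the solution is uniformly continuous in $L^2$. Hence $|z(t)-z(s)|\le L(1+|t-s|)$ for some $L$.

\medskip
\noindent\textit{Step 1: The center moves to the right.}
Let $z_x$ be the first coordinate of $z$ and $j_0=\inf_\cK J$. Apply \eqref{kato} on $[s,s+T]$ with $\psi=R\tanh((x-z_x(s))/R)$ and $R=AT$. Since $0\le\psi_x\le1$,
\[
\frac d{dt}\int\psi u^2\ge j_0-2\int(1-\psi_x)|u|^{p+1}-CR^{-2}\ge\frac{j_0}2 ,
\]
if $A$ and then $T$ are large. By compactness, $\int\psi u^2(t)=M(u)\psi(z_x(t))+o(T)$. Thus $z_x(s+T)-z_x(s)\ge j_0T/(4M(u))$ for a fixed large $T$. Iterating, we find $v>0$ and $\mu_0\in(0,\frac12]$ such that, for $\nu=(1,\mu)$ with $|\mu|\le\mu_0$,
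\begin{equation}\label{speed}
\nu\cdot(z(t)-z(s))\ge2v(t-s)-C\qquad(s\le t).
\end{equation}

\medskip
\noindent\textit{Step 2: Monotonicity from infinite time.}
Let $\Psi(r)=\frac2\pi\arctan e^{\kappa r}$ with $4\kappa^2\le v$. For $R>0$ and $t\le t_0$, set
\[
I(t)=\int u^2(t,X)\,\Psi\big(\nu\cdot(X-z(t_0))-R+v(t_0-t)\big)\,dX .
\]
By \eqref{kato} and $|\Psi'''|\le\kappa^2\Psi'$,
\[
I'(t)\le-\frac12\int\Psi'\big(|\nabla u|^2+vu^2\big)+2\int\Psi'|u|^{p+1}.
\]
The part of the last integral where $|X-z(t)|>R_0$ is at most
\[
\|u\|^{p-1}_{L^{2(p-1)}(|X-z(t)|>R_0)}\|\sqrt{\Psi'}\,u\|_{L^4}^2 .
\]
For $R_0$ large, it is absorbed by the first integral, using Sobolev's inequality. On $|X-z(t)|\le R_0$, \eqref{speed} gives $\Psi'\le Ce^{-\kappa(R+v(t_0-t))}$.

Also $I(t)\to0$ as $t\to-\infty$, by \eqref{speed} and compactness. Integrating from $-\infty$, we get $I(t_0)\le Ce^{-\kappa R}$. The symmetry $u(-t,-X)$ gives the same bound in the directions $-\nu$. Finitely many of these directions control $|X|$, so for a smaller $\kappa$,
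\begin{equation}\label{L2decay}
\int e^{\kappa|X-z(t)|}u^2(t,X)\,dX\le C .
\end{equation}
In particular, $z(t)$ may be replaced by the center of mass.

\medskip
\noindent\textit{Step 3: Smoothness.}
Let $U(t)$ be the linear group. For $a,t>0$, the operator $e^{ax}U(t)e^{-ax}$ is a Fourier multiplier of modulus $\exp(ta(a^2-3\xi^2-|\eta|^2))$. For $t\le1$ it therefore gains $r$ derivatives at the cost $Ct^{-r/2}$.

Suppose that $u^p$ is bounded in $L^q((t-1,t+1);H^s)$, uniformly in $t$, with $s>0$ and $q>2$. By \eqref{L2decay}, $u^p$ decays exponentially in $L^1$. By interpolation, the bound survives multiplication by $e^{\pm a(x-z_x(t))}$, with a loss of regularity that tends to zero with $a$. Write Duhamel's formula from $t-1$ with the sign $+$, and from $t+1$ with the sign $-$. Adding the two estimates, we obtain
\begin{equation}\label{gain}
\sup_t\|u(t)\|_{H^{s'}}\le C\qquad\text{for all } s'<s+1-2/q .
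\end{equation}

If $d=2$, we may take $q=\infty$ and any $s<1$. This bounds $u$ in $H^{3/2}$.

If $d=3$, we have $\|U(t)\varphi\|_{L^4_{t,X}}\lesssim\|\varphi\|_{L^2}$. This follows from the embedding $\dot H^{1/4}_x\subset L^4_x$ and the Strichartz estimate for $e^{it\xi\Delta_y}$, whose constant is $C|\xi|^{-1/4}$. So $u$ is bounded in $L^4_tW^{1,4}$ on unit time intervals, and $u^3$ in $L^4_tW^{1,12/7}\subset L^4_tH^{3/4}$. By \eqref{gain}, $u$ is bounded in $H^{6/5}$. Then $u^3$ is bounded in $H^{3/5}$, and \eqref{gain} bounds $u$ in some $H^{s'}$ with $s'>\frac32$.

In both cases we have reached an algebra. Iterating \eqref{gain} bounds $u$ in every $H^k$, and interpolation with \eqref{L2decay} gives \eqref{expdecay}.
\end{proof}

\section{A uniqueness theorem for a linear equation}\label{sec:linear}

In this section and the next we write the formulas for $d=3$. For $d=2$, delete everything that carries the index $3$. Set
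\[
x_1=\tfrac12(x+\sqrt3\,y_1),\qquad x_2=\tfrac12(x-\sqrt3\,y_1),\qquad x_3=y_2 ,
\]
and take $t/2$ as the new time. We now write $X=(x_1,x_2,x_3)$, and (gZK) becomes
\begin{equation}\label{sym}
\partial_tu+(\partial_1^3+\partial_2^3)u+(\partial_1+\partial_2)(\partial_3^2u+u^p)=0 .
\end{equation}
Let $c=(c_1,c_2,0)$ with $c_2>0$. In the frame moving with velocity $c$, we consider
\begin{equation}\label{lin}
\partial_tw+(\partial_1^3+\partial_2^3)w+(\partial_1+\partial_2)\partial_3^2w-c\cdot\nabla w=g,\qquad g=-(\partial_1+\partial_2)(Vw).
\end{equation}
We assume that, for a Lipschitz curve $\rho$ and all $\alpha$,
\begin{equation}\label{loc}
|\partial^\alpha V|+|\partial^\alpha w|\le C_\alpha e^{-\kappa|X-\rho(t)|}.
\end{equation}
A bound by $e^{o(|t|)}$ means a bound by $C_\varepsilon e^{\varepsilon|t|}$ for every $\varepsilon>0$.

\subsection{The defect}

We say that $f$ is \emph{tempered at} $a\in\RR^d$ if $|\partial^\alpha f|\le e^{o(|t|)}e^{-a'\cdot X}$ for all $\alpha$ and all $a'$ near $a$. If $g$ is tempered at $a$, then
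\[
G(t,\zeta)=\int e^{\zeta\cdot X}g(t,X)\,dX
\]
is holomorphic for $\re\zeta$ near $a$. It is bounded there by $e^{o(|t|)}\langle\xi\rangle^{-k}$ for every $k$, where $\xi=\im\zeta$. Set
\[
h=h_1+h_2,\qquad h_j=\zeta_j^3-(c_j-\zeta_3^2)\zeta_j ,
\]
and
\begin{equation}\label{Phi}
\Phi(t,\zeta)=
\begin{dcases}
\int_{-\infty}^te^{(t-s)h(\zeta)}G(s,\zeta)\,ds&\text{if }\re h(\zeta)<0,\\
-\int_t^{+\infty}e^{(t-s)h(\zeta)}G(s,\zeta)\,ds&\text{if }\re h(\zeta)>0 .
\end{dcases}
\end{equation}
If $w$ is also tempered at $\re\zeta$, its Laplace transform $\int e^{\zeta\cdot X}w$ solves $(\partial_t-h)\int e^{\zeta\cdot X}w=G$ and grows subexponentially. It therefore equals $\Phi$.

Let $0<\delta<\sqrt{c_2}$ and $\gamma_\delta=\delta(c_2-\delta^2)$. For $\zeta_3=i\xi_3$ and $\re\zeta_2=\pm\delta$ we have
\begin{equation}\label{gap}
\re h_2=\mp\big(\gamma_\delta+3\delta\xi_2^2+\delta\xi_3^2\big).
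\end{equation}
Suppose that $g$ is tempered on the segment $\{\re\zeta_1\}\times[-\delta,\delta]\times\{0\}$. We define
\begin{align*}
W^-(t,\zeta_1,x_2,\zeta_3)&=\frac1{2\pi}\int_{\re\zeta_2=\delta}e^{-\zeta_2x_2}\Phi\,d\xi_2&&\text{if }\re h_1<\gamma_\delta,\\
W^+(t,\zeta_1,x_2,\zeta_3)&=\frac1{2\pi}\int_{\re\zeta_2=-\delta}e^{-\zeta_2x_2}\Phi\,d\xi_2&&\text{if }\re h_1>-\gamma_\delta .
\end{align*}
These functions are holomorphic in $(\zeta_1,\zeta_3)$ near each point where they are defined. Indeed, a small real part in $\zeta_3$ adds to $\re h_2$ a term that is linear in $\xi_2$, and \eqref{gap} absorbs it.

The \emph{defect} is $D=W^--W^+$, defined where $|\re h_1|<\gamma_\delta$. If $w$ is tempered on the segment above, Fourier inversion shows that $W^\pm$ both equal the transform of $w$ in $(x_1,x_3)$. In that case $D=0$.

For $a=\re\zeta_1>0$ and $\zeta_3=i\xi_3$, the equation $\re h_1=0$ defines the real analytic manifold
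\[
\Gamma=\{(a+i\xi_1,i\xi_3):\ a>0,\ a^2=c_1+3\xi_1^2+\xi_3^2\}.
\]
On $\Gamma$ the defect is real analytic, and by Cauchy's theorem it does not depend on $\delta$. If $c_1>0$, we call $(\sqrt{c_1},0)$ the \emph{vertex} of $\Gamma$.

\subsection{The uniqueness statement}

\begin{proposition}\label{unique}
Assume \eqref{lin}, \eqref{loc} and the following.
\begin{enumerate}
\item[(H1)] As $|t|\to\infty$, $\rho_1(t)\le o(|t|)$, $\rho_2(t)-\rho_1(t)=o(|t|)$ and $\rho_3(t)=o(|t|)$.
\item[(H2)] For some $C_0$, the set $\mathcal G$ of times $t$ such that
\[
\sgn(s)\big(\rho_2(t+s)-\rho_2(t)\big)\ge-\tfrac12c_2|s|-C_0\qquad\text{for all }s\in\RR
\]
has positive lower density in both half-lines.
\item[(H3)] Either $c_1\le0$; or $c_1>0$, $g$ is tempered at $(\sqrt{c_1},0,0)$, and for all $(t,x_2)$ the defect vanishes on $\Gamma$ near the vertex.
\end{enumerate}
Then $w=0$.
\end{proposition}

\begin{proof}
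Fix $\delta>0$ with $12\delta<\kappa$ and $4\delta^2\le c_2$. If $c_1>0$, we also ask that $9\delta^2<c_1$. By (H1), $a\cdot\rho(t)\le o(|t|)$ whenever $a_1+a_2\ge0$. So $w$ and $g$ are tempered at every $a$ with $|a|<\kappa$ and $a_1+a_2>0$.

\medskip
\noindent\textit{Step 1: Decay at every exponential rate in $x_1$.}
We show that for all $\lambda\ge8\delta$,
\begin{equation}\tag{$P_\lambda$}
|\partial^\alpha w|\le e^{o(|t|)}e^{-ax_1+\delta|x_2|}\qquad\text{for all }\alpha\text{ and all }a\in[4\delta,\lambda].
\end{equation}
This holds for $\lambda=8\delta$. Assume $(P_\lambda)$. By (H1),
\[
4\delta x_1+3\delta|x_2|+\delta|x_3|-\kappa|X-\rho|\le4\delta\rho_1+3\delta|\rho_2|+\delta|\rho_3|\le o(|t|).
\]
Together with \eqref{loc}, this shows that $g$ is tempered at $(a,b,0)$ for $3\delta<a<\lambda+4\delta$ and $|b|<2\delta$.

The defect is thus defined on $\Gamma\cap\{3\delta<a<\lambda+4\delta\}$, and it vanishes there by analyticity. Indeed, if $c_1>0$, this set is either empty or connected and contains the vertex, so (H3) applies. If $c_1\le0$, each component meets $\{a<8\delta\}$, where $w$ is tempered.

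For fixed $(t,x_2,\xi_3)$, define $W=W^-$ where $\re h_1\le0$ and $W=W^+$ where $\re h_1\ge0$. By Morera's theorem, $W$ is holomorphic in $3\delta<\re\zeta_1<\lambda+4\delta$. On the contours that define $W$ we have $|\re h|\ge\gamma_\delta$. Hence, on closed substrips and for all $j,k$,
\[
|\partial_{x_2}^jW|\le e^{o(|t|)}e^{\delta|x_2|}\langle(\xi_1,\xi_3)\rangle^{-k}.
\]
On $\re\zeta_1=4\delta$, $W$ is the transform of $w$. Inverting it and shifting the line of integration gives, for $a\in[4\delta,\lambda+3\delta]$,
\begin{equation}\label{inversion}
w(t,X)=\frac1{(2\pi)^{d-1}}\int_{\re\zeta_1=a}e^{-\zeta_1x_1-i\xi_3x_3}\,W\,d\xi_1\,d\xi_3 .
\end{equation}
This proves $(P_{\lambda+3\delta})$.

\medskip
\noindent\textit{Step 2: An integral inequality.}
Let $\lambda$ be large and $f=e^{\lambda x_1}w$. In \eqref{inversion} with $a=\lambda$, insert \eqref{Phi}. For each fixed $s$, move $\zeta_2$ back to the imaginary axis. We obtain
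\begin{equation}\label{green}
f(t)=-\int_\RR\mathcal R(t-s)(\partial_1+\partial_2-\lambda)(Vf)(s)\,ds .
\end{equation}
Here $\mathcal R(t)$ acts at the frequency $\xi'=(\xi_1,\xi_3)$ as
\[
\sgn(t)\,\mathbf 1_{\{tS<0\}}\,e^{th_1}\,\mathcal A(t),\qquad S=\re h_1=\lambda(\lambda^2-c_1-3\xi_1^2-\xi_3^2),
\]
and $\mathcal A(t)=\exp\big(t(-\partial_2^3+(c_2+\xi_3^2)\partial_2)\big)$ is an Airy group in $x_2$.

Let $\chi(r)=e^{-2\delta\langle r\rangle}$ and $\chi_t(X)=\prod_j\chi(x_j-\rho_j(t))$, so that $|V(t)|\le C\chi_t^2$. Set $n(t)=\|\chi_tf(t)\|_{L^2}$. Step 1 with $a=\lambda-\delta$, and (H1), give
\begin{equation}\label{ntemp}
n(t)\le e^{o(|t|)}e^{\delta\rho_1(t)+\delta|\rho_2(t)|}\le e^{o(|t|)}.
\end{equation}
By \eqref{green},
\begin{equation}\label{volterra}
n(t)\le C\int_\RR k(t,s)n(s)\,ds,\qquad k(t,s)=\|\chi_t\mathcal R(t-s)(\partial_1+\partial_2-\lambda)\chi_s\|_{L^2\to L^2}.
\end{equation}

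\begin{Claim}\label{kernel}
Let $\tau=|t-s|$ and $\gamma_0=\delta c_2/4$. With constants independent of large $\lambda$,
\[
k(t,s)\lesssim
\begin{cases}
\lambda^{-1/2}\tau^{-3/4}&\text{if }\tau\le1,\\
\lambda^{-1}\tau^{-4/3}&\text{if }\tau\ge1,\\
\lambda^{-1}e^{-\gamma_0\tau}&\text{if }\tau\ge1\text{ and }\mathcal G\text{ meets the interval between }s\text{ and }t.
\end{cases}
\]
\end{Claim}

\begin{proof}[Proof of Claim \ref{kernel}]
Let $\mathcal Q$ range over the unit cubes of a lattice in $\xi'$. If $F$ is the Fourier transform in $(x_1,x_3)$ of $\chi(x_1)\chi(x_3)\phi$, Sobolev's inequality gives
\[
\sum_{\mathcal Q}\sup_{\mathcal Q}\|F\|_{L^2_{x_2}}^2\lesssim\|\phi\|_{L^2}^2 .
\]
So a multiplier $m(\xi')$ with values in the operators on $L^2_{x_2}$, placed between two such weights, has norm at most $C\sup_{\mathcal Q}\int_{\mathcal Q}\|m\|$. Translating the weights only changes $m$ by a phase. Therefore $k\lesssim N_1B_0+N_0B_1$, where
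\begin{align*}
N_j&=\sup_{\mathcal Q}\int_{\mathcal Q}(\lambda+|\xi'|)^je^{-\tau|S|}\,d\xi',\\
B_j&=\sup_{\xi_3}\big\|\chi(\cdot-\rho_2(t))\,\partial_2^j\mathcal A(t-s)\,\chi(\cdot-\rho_2(s))\big\|_{L^2\to L^2}.
\end{align*}

On cubes that meet $\{|\xi'|\le\lambda/4\}$ we have $S\gtrsim\lambda^3$. On every other cube, one partial derivative of $S$ is $\gtrsim\lambda|\xi'|$ in absolute value. Moreover $|S|\gtrsim\lambda|\xi'|^2$ for $|\xi'|\ge2\lambda$. Hence
\[
N_0\lesssim\min\big(1,(\lambda^2\tau)^{-1}\big),\qquad N_1\lesssim\min\big((\lambda\tau)^{-1},\ \lambda+(\lambda\tau)^{-1/2}\big).
\]
For $\tau\le1$, this gives $N_0\lesssim\lambda^{-1/2}\tau^{-1/4}$ and $N_1\lesssim\lambda^{-1/2}\tau^{-3/4}$.

Conjugating $\mathcal A$ by $e^{\pm\delta x_2}$ and using \eqref{gap}, we get
\begin{equation}\label{Bj}
B_j\lesssim(1+\tau^{-j/2})\exp\Big(-\gamma_\delta\tau-\delta\sgn(t-s)\big(\rho_2(t)-\rho_2(s)\big)\Big).
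\end{equation}
As $\rho$ is Lipschitz, the first bound follows. If $\mathcal G$ contains a time between $s$ and $t$, the exponential in \eqref{Bj} is at most $Ce^{-\gamma_0\tau}$. This gives the third bound.

For the second, take $t>s$; the other case is symmetric. The kernel of $\mathcal A(\tau)$ is
\[
(3\tau)^{-1/3}\mathrm{Ai}\big((3\tau)^{-1/3}(x_2-x_2'+(c_2+\xi_3^2)\tau)\big).
\]
We have $|\mathrm{Ai}|\lesssim1$ and $|\mathrm{Ai}'(r)|\lesssim1+\max(-r,0)^{1/4}$. Since $|\rho_2(t)-\rho_2(s)|\lesssim\tau$, the Hilbert--Schmidt norm gives $B_0+B_1\lesssim\tau^{-1/3}$ for $\tau\ge1$.
\end{proof}

\noindent\textit{Step 3: Conclusion.}
Let $m(t)=\exp(\frac{\gamma_0}2\ell(t))$, where $\ell(t)$ is the measure of the part of $\mathcal G$ between $0$ and $t$. By (H2) and \eqref{ntemp}, $n/m$ is bounded. We always have $m(s)\le e^{\gamma_0|t-s|/2}m(t)$, and $m(s)=m(t)$ if $\mathcal G$ does not meet the interval between $s$ and $t$. Claim \ref{kernel} and \eqref{volterra} now yield
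\[
\sup_t\frac{n(t)}{m(t)}\le C\lambda^{-1/2}\sup_t\frac{n(t)}{m(t)},
\]
with $C$ independent of $\lambda$. For $\lambda$ large, $n=0$.
\end{proof}

\section{Proof of Theorem \ref{liouville}}\label{sec:liouville}

We keep the variables of \eqref{sym}. Let $\cK_0$ be the set of elements of $\cK$ whose center of mass is $0$. By Proposition \ref{decay}, $\cK_0$ is compact in every $H^k$, and $u(0)\mapsto u(t,\cdot+z(t))$ is a continuous flow on it. By \eqref{kato}, $z'(t)$ is a continuous function of the state in $\cK_0$.

Each invariant probability measure on $\cK_0$ thus has a \emph{mean velocity} $c\in\RR^d$, the integral of $z'$. Since $x=x_1+x_2$ and $\inf_\cK J>0$, the sum $c_1+c_2$ is bounded below by a positive constant.

\medskip
\noindent\textit{Step 1: Decay up to the natural rate.}

\begin{Lem}\label{rate}
Let $u$ be a solution with values in $\cK$. Let $j\in\{1,2\}$, $v>0$ and $|\lambda|<\sqrt v$.
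\begin{enumerate}
\item If $z_j(t)=vt+o(|t|)$, then $|\partial^\alpha u|\le e^{o(|t|)}e^{-\lambda(x_j-z_j(t))}$ for all $\alpha$.
\item If for each $v'<v$ we have $z_j(t)-z_j(s)\ge v'(t-s)-C_{v'}$ for all $s\le t$, then the same bound holds with a constant in place of $e^{o(|t|)}$.
\end{enumerate}
\end{Lem}

\begin{proof}
By symmetry, assume $\lambda>0$. The linear group $U$ of \eqref{sym} satisfies $\|e^{\lambda x_j}U(t)e^{-\lambda x_j}\|_{L^2\to L^2}\le e^{\lambda^3t}$ for $t\ge0$. For small $\lambda$, \eqref{expdecay} then shows that $U(t-s)u(s)\to0$ in the weighted space as $s\to-\infty$. So Duhamel's formula holds from $-\infty$. With $g=-(\partial_1+\partial_2)u^p$, we get for every $\lambda>0$
\[
\|e^{\lambda(x_j-z_j(t))}\partial^\alpha u(t)\|_{L^2}\le\int_{-\infty}^te^{\lambda^3(t-s)-\lambda(z_j(t)-z_j(s))}\|e^{\lambda(x_j-z_j(s))}\partial^\alpha g(s)\|_{L^2}\,ds .
\]
Suppose that the conclusion holds at the rate $\lambda/2$. Two of the $p\ge3$ factors in $g$ absorb the weight, and a third gives square integrability. If $\lambda^2<v$, the integral converges and gives the conclusion at the rate $\lambda$, by Sobolev's inequality. We start from \eqref{expdecay} and iterate.
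\end{proof}

For $c_1,c_2>0$, consider the rhombus
\[
\mathcal B=\Big\{(a_1,a_2,0):\ \frac{|a_1|}{\sqrt{c_1}}+\frac{|a_2|}{\sqrt{c_2}}<1\Big\}.
\]
Suppose that Lemma \ref{rate} applies for $j=1,2$ with $v=c_j$. Taking geometric means of its bounds and of \eqref{expdecay}, we obtain the weight $e^{-a\cdot(X-z(t))}$ for the derivatives of $u$, for all $a$ in a neighborhood of $\mathcal B$ in $\RR^d$. The derivatives of $u^p$ admit this weight for all $a$ in a neighborhood of $3\mathcal B$.

\medskip
\noindent\textit{Step 2: There is no transverse drift.}

\begin{Claim}\label{nodrift}
The mean velocity of every ergodic measure satisfies $c_1=c_2$ and $c_3=0$.
\end{Claim}

\begin{proof}
Suppose not. Equation (gZK) is invariant under orthogonal transformations of $y$, so we may assume that $c_3=0$ and $c_1<c_2$. Then $c_2>0$.

By Birkhoff's theorem, almost every orbit satisfies $\rho(t):=z(t)-ct=o(|t|)$. Hence, for $C_0$ large, the states for which $0\in\mathcal G$ form a set of positive measure. A second application of the theorem gives an orbit that satisfies both (H1) and (H2). In the moving frame, $w=u$ solves \eqref{lin} with $V=u^{p-1}$.

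Let us check (H3) when $c_1>0$. By Step 1, $u$ is tempered on $\mathcal B$ and $g$ is tempered on $3\mathcal B$. Take $\delta=\sqrt{c_1/3}$. Because $c_2>c_1$,
\begin{equation}\label{barrier}
\gamma_\delta=\delta(c_2-\delta^2)>2(c_1/3)^{3/2}=\max_{0\le a\le\sqrt{c_1}}|a^3-c_1a| .
\end{equation}
Moreover $[0,\sqrt{c_1}]\times[-\delta,\delta]\times\{0\}\subset3\mathcal B$. So the defect is holomorphic in $(\zeta_1,\zeta_3)$ on a connected neighborhood of $[\frac13\sqrt{c_1},\sqrt{c_1}]\times\{0\}$.

The segment $\{\frac13\sqrt{c_1}\}\times[-\delta,\delta]\times\{0\}$ lies in $\mathcal B$. Thus the defect vanishes near $(\frac13\sqrt{c_1},0)$, and by analyticity it vanishes near the vertex. Proposition \ref{unique} gives $u=0$, a contradiction.
\end{proof}

\noindent\textit{Step 3: A solution that stays behind a ray.}
By ergodic decomposition, all mean velocities have the form $(v,v,0)$. Let $v>0$ be the smallest value that occurs. It is attained by an ergodic measure. Set $c=(v,v,0)$.

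Limits of time averages over long intervals are invariant measures. Therefore, uniformly over all orbits, the increments of $z_2-z_1$ and of $z_3$ are sublinear. For the same reason, the hypothesis of Lemma \ref{rate}(2) holds for $j=1,2$.

Take an orbit with $z_1(t)-vt=o(|t|)$, and let $t_n$ maximize $z_1(t)-vt-|t|/n$. Then $z_1(t_n+s)-z_1(t_n)\le vs+|s|/n$ for all $s$. A limit point in $\cK_0$ of the states at the times $t_n$ generates a solution for which $\rho(t)=z(t)-ct$ satisfies
\begin{equation}\label{behind}
\rho_1(t)\le0\qquad\text{for all }t\in\RR .
\end{equation}
From now on $u$ is this solution, written in the moving frame. Conditions (H1) and (H2) hold, the latter with $\mathcal G=\RR$.

The function $w=\partial_tu$ solves \eqref{lin} with $V=pu^{p-1}$, and by the equation it obeys the same weighted bounds as $u$. It suffices to verify (H3) for $w$. Proposition \ref{unique} then gives $\partial_tu=0$. In the original variables, $u$ travels along the $x$-axis with positive speed, and integration in $x$ shows that it is a solitary wave.

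\medskip
\noindent\textit{Step 4: The non zero temporal frequencies.}
Inequality \eqref{barrier} is now an equality, so we argue differently. Let $G$ and $\Phi$ be associated with $u$, that is, with $g=-(\partial_1+\partial_2)u^p$. By Step 1 and (H1), $u$ is tempered on $\mathcal B\cap\{a_1+a_2>0\}$, while $g$ and $\partial_tg$ are tempered on $3\mathcal B\cap\{a_1+a_2>0\}$.

Fix $t$. Call a point of $\{\re h=0\}$ \emph{regular} if $\Phi(t,\cdot)$ extends holomorphically to a neighborhood of it. Points whose real part lies in $\mathcal B\cap\{a_1+a_2>0\}$ are regular.

\begin{Claim}\label{regular}
Let $(\zeta_1,i\xi_3)\in\Gamma$ with $\re\zeta_1<2\sqrt v$, and let $\xi_2\in\RR$. If $h(\zeta_1,i\xi_2,i\xi_3)=i\tau$ with $\tau\neq0$, then $(\zeta_1,i\xi_2,i\xi_3)$ is regular.
\end{Claim}

\begin{proof}
We join this point to a regular one by a path in $\{h=i\tau\}$, along which $\partial h/\partial\zeta_2\neq0$ and $g$ is tempered. Lemma \ref{hartogs} then applies.

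First move $(\xi_1,\xi_3)$ to $0$ along a segment, staying on $\Gamma$. Adjust $\xi_2$ so that $h=i\tau$. This is possible because $\im h_2=-\xi_2^3-(v+\xi_3^2)\xi_2$ is a diffeomorphism of $\RR$ in the variable $\xi_2$. We arrive at $\zeta_1=\sqrt v$ and $\zeta_3=0$.

Next let $\zeta_1=a$ decrease from $\sqrt v$ to $\frac13\sqrt v$. Continue $\zeta_2=-\beta+i\xi_2$ as a root of
\[
\zeta_2^3-v\zeta_2=i\tau+a(v-a^2).
\]
The root stays bounded, and it can be continued as long as $|\beta|<\sqrt{v/3}$, since $\re(3\zeta_2^2-v)<0$ there. As $\tau\ne0$, we have $\xi_2\ne0$. The real part of the equation reads
\[
\beta(v-\beta^2)+3\beta\xi_2^2=a(v-a^2).
\]
The function $r(v-r^2)$ increases on $[0,\sqrt{v/3}]$, and its maximum over $r\ge0$ is reached at $\sqrt{v/3}$. Hence $0\le\beta<\min(a,\sqrt{v/3})$ along the whole path.

The real part $(a,-\beta,0)$ thus remains in $3\mathcal B\cap\{a_1+a_2>0\}$. At the endpoint $a+\beta<\frac23\sqrt v$, so it lies in $\mathcal B$.
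\end{proof}

\noindent\textit{Step 5: The zero frequency.}
Fix $\xi_2\in\RR$ and a small $\xi_3$. Near $\zeta_1=\sqrt v$, use $\eta=h_1(\zeta_1,i\xi_3)$ as a coordinate, on a disc centered at $0$ that does not depend on $(\xi_2,\xi_3)$. Then $h=\eta-\eta_0$, with $\eta_0=-h_2(i\xi_2,i\xi_3)\in i\RR$.

Here we use \eqref{behind}. With Lemma \ref{rate}(2), it shows that $|G(s,\zeta_1,i\xi_2,i\xi_3)|\le C_k\langle\xi_2\rangle^{-k}$ \emph{uniformly in $s$}. By \eqref{Phi},
\begin{equation}\label{oneover}
|\Phi|\le\frac{C_k\langle\xi_2\rangle^{-k}}{|\re\eta|}.
\end{equation}
By Claim \ref{regular}, $\Phi$ extends holomorphically to the disc, except possibly at $\eta_0$. By \eqref{oneover} and Lemma \ref{twolines}, it has at most a simple pole there.

Let $\Phi_w$ be the function \eqref{Phi} associated with $w=\partial_tu$. An integration by parts in $s$ gives
\[
\Phi_w=h\Phi+G .
\]
So $\Phi_w$ is holomorphic in the whole disc, and it still satisfies bounds of the form \eqref{oneover}. By Lemma \ref{twolines}, $|\Phi_w|\le C_k\langle\xi_2\rangle^{-k}$ on a smaller disc. Consequently
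\[
\frac1{2\pi}\int_\RR e^{-i\xi_2x_2}\Phi_w\,d\xi_2
\]
is holomorphic in $\eta$ on that disc. Shifting the line of integration shows that it equals the function $W^-$ of $w$ for $\re\eta<0$, and $W^+$ for $\re\eta>0$. By continuity, the defect of $w$ vanishes for $\re\eta=0$, that is, on $\Gamma$ near the vertex. This is (H3), and Theorem \ref{liouville} is proved.\qed

\section{Proof of Theorem \ref{blowup}}\label{sec:blowup}

We return to the original variables. Let $\theta=d(p-1)/4\ge1$ and
\begin{equation}\label{K}
K(\varphi)=\int|\nabla\varphi|^2-\frac{2\theta}{p+1}\int\varphi^{p+1}=2\theta E(\varphi)-(\theta-1)\int|\nabla\varphi|^2 .
\end{equation}
By Pohozaev's identities, $K$ vanishes on the profile of every solitary wave. By \eqref{K}, $K\ge0$ implies $E\ge0$.

Suppose that the conclusion of Theorem \ref{blowup} fails. By the local theory, $T^*=+\infty$ and $\|u(t)\|_{H^1}\le N$ for some $N$ and all $t\ge0$. We shall construct a non dispersive family moving to the right on which $K<0$. This contradicts Theorem \ref{liouville}.

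Define two constants $\varepsilon,e_0\ge0$ as follows. In the critical case, $\varepsilon=-E(u_0)/M(u_0)>0$ and $e_0=0$. In the supercritical case, $\varepsilon=0$ and $e_0=\max(E(u_0),0)$. Set
\[
\mathcal U=\{\varphi\in H^1:\ M(\varphi)\le M(u_0),\ E(\varphi)+\varepsilon M(\varphi)\le e_0,\ K(\varphi)<0\}.
\]
By \eqref{K}, $K(Q)=0$ and our assumptions, $u_0\in\mathcal U$.

\medskip
\noindent\textit{Step 1: Variational estimates.}

\begin{Claim}\label{var}
There is $\delta>0$ such that $K\le-\delta$ and $J\ge\delta$ on $\mathcal U$.
\end{Claim}

\begin{proof}
In the critical case, $K=2E$ and $J=2\int\varphi_y^2-6E$. Negative energy implies $M\ge M(Q)$. So $E\le-\varepsilon M(Q)$ on $\mathcal U$, which gives the claim.

In the supercritical case, $KM^\sigma$, $JM^\sigma$ and $EM^\sigma$ are scale invariant, and $M\le M(u_0)$. We may thus rescale to $M(\varphi)=M(Q)$. Then $E(\varphi)\le E(Q)-\delta_0$, with $\delta_0>0$ depending only on $u_0$. Write
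\[
A=\frac1d\int|\nabla Q|^2,\qquad\int\varphi_x^2=A\alpha_1,\qquad\int|\nabla_y\varphi|^2=(d-1)A\alpha_2,\qquad\int\varphi^{p+1}=\beta\int Q^{p+1}.
\]
We have $\frac1{p+1}\int Q^{p+1}=\frac{2A}{p-1}$ and $E(Q)=A(\frac d2-\frac2{p-1})$. The sharp Gagliardo--Nirenberg inequality, after separate dilations in $x$ and $y$, gives
\begin{equation}\label{GN}
\beta\le(\alpha_1\alpha_2^{d-1})^{\frac{p-1}4}\le\alpha^\theta,\qquad\alpha=\frac{\alpha_1+(d-1)\alpha_2}d .
\end{equation}
The condition $K<0$ reads $\alpha<\beta$. Hence $\alpha>1$, $\beta>1$ and $\alpha_1\alpha_2^{d-1}>1$. By \eqref{K}, $K(\varphi)\le2\theta(E(\varphi)-E(Q))\le-2\theta\delta_0$.

Eliminating $\beta$ by means of $E(\varphi)<E(Q)$, we find
\[
J(\varphi)/A>(p-3)\alpha_1+(p-1)(d-1)\alpha_2-pd+\frac{4p}{p-1}.
\]
If $d=2$ and $p\ge4$, the right side is at least
\[
2\sqrt{(p-1)(p-3)}-2(p-2)+\frac4{p-1}\ge\frac4{p-1}-\frac2{p-2}>0 .
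\]
If $d=p=3$, it equals $4\alpha_2-3$, and we check that $\alpha_2>1$. This is clear if $\alpha_1\le1$. In general, \eqref{GN} and $E(\varphi)<E(Q)$ give $\frac12\alpha_1+\alpha_2-\sqrt{\alpha_1}\,\alpha_2<\frac12$, that is,
\[
(\sqrt{\alpha_1}-1)(\sqrt{\alpha_1}+1-2\alpha_2)<0 .
\]
So $\alpha_2>1$ when $\alpha_1>1$ as well.
\end{proof}

By Claim \ref{var} and continuity, the flow preserves $\mathcal U$.

\medskip
\noindent\textit{Step 2: Extraction of a profile.}
Let $\mathcal Y$ be the set of $\varphi\in\mathcal U$ whose solution is global and bounded by $N$ in $H^1$ for all $t\in\RR$.

\begin{Claim}\label{profile}
Let $\varphi_n\in\mathcal U$ generate solutions that are bounded by $N$ on $[-n,n]$. Then, after translations and along a subsequence, $\varphi_n$ converges weakly in $H^1$ to an element of $\mathcal Y$.
\end{Claim}

\begin{proof}
We use the profile decomposition in $H^1$ \cite{HK}. Along a subsequence, it provides weak limits $\varphi^j$ of translates of $\varphi_n$ such that
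\[
\sum_jM(\varphi^j)\le\lim M(\varphi_n),\qquad\sum_j\int|\nabla\varphi^j|^2\le\lim\int|\nabla\varphi_n|^2,\qquad\sum_j\int(\varphi^j)^{p+1}=\lim\int\varphi_n^{p+1}.
\]
Hence $\sum_jK(\varphi^j)\le-\delta$ and $\sum_j(E+\varepsilon M)(\varphi^j)\le e_0$. Some profiles therefore have $K<0$, and the others contribute non negative terms to the second sum. Since $e_0\ge0$, one of the profiles with $K<0$ satisfies $E+\varepsilon M\le e_0$. It belongs to $\mathcal U$, and to $\mathcal Y$ by weak continuity of the flow.
\end{proof}

\noindent\textit{Step 3: Conclusion.}
Claim \ref{profile}, applied to $\varphi_n=u(n)$, shows that $\mathcal Y$ is not empty. On $\mathcal Y$, the condition $K<0$ and the Gagliardo--Nirenberg inequality give
\[
1\le CN^{2\theta-2}M^{\frac{p+1}2-\theta}.
\]
As $\frac{p+1}2>\theta$, we have $M_*:=\inf_{\mathcal Y}M>0$.

Let $\varphi_n\in\mathcal Y$ with $M(\varphi_n)\to M_*$. The weak limit given by Claim \ref{profile} has mass at least $M_*$. Its mass is therefore $M_*$, and the convergence is strong in $L^2$.

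The set $\cK=\{\varphi\in\mathcal Y:\ M(\varphi)=M_*\}$ is thus non empty and satisfies (1) and (2) of Definition \ref{family}. It satisfies (3) by Claim \ref{var}. By Theorem \ref{liouville}, it contains the profile of a solitary wave, for which $K=0$. But $K<0$ on $\cK$. This contradiction proves Theorem \ref{blowup}.\qed

\section{Appendix: Two lemmas of complex analysis}

Both lemmas are classical. We include the proofs.

\begin{Lem}\label{hartogs}
Let $h$ be holomorphic on an open set $\Omega\subset\CC^d$, and let $\Phi$ be holomorphic on $\Omega\setminus\{\re h=0\}$. Consider a path in $\Omega\cap\{h=i\tau\}$, with $\tau\in\RR$, on which $\nabla h\ne0$. If $\Phi$ extends holomorphically near one point of the path, it does so near every point of the path.
\end{Lem}

\begin{proof}
Near a point of the path, choose holomorphic coordinates $(\eta,\omega)\in\{|\eta|<3r\}\times\Delta$, where $\eta=h-i\tau$ and $\Delta$ is a ball. By connectedness, it suffices to show that an extension near one point $(0,\omega_0)$ yields an extension near each point of $\{0\}\times\Delta$.

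Expand $\Phi=\sum_na_n(\omega)(\eta+r)^n$ for $|\eta+r|<r$. On any smaller concentric ball $\Delta_1$, we have $|a_n|\le C_{r_1}r_1^{-n}$ for every $r_1<r$. The closed disc $|\eta+r|\le r$ meets the imaginary axis only at $0$. So near $\omega_0$ we have $|a_n|\le Cr_2^{-n}$ for some $r_2>r$.

Let $\Delta_2\Subset\Delta_1$ be a ball containing $\omega_0$. The two-constants theorem gives $\vartheta\in(0,1)$, independent of $r_1$ and $n$, such that
\[
|a_n|\le C'_{r_1}\big(r_2^{\vartheta}r_1^{1-\vartheta}\big)^{-n}\qquad\text{on }\Delta_2 .
\]
Taking $r_1$ close to $r$, we see that the series converges on $\{|\eta+r|<r_3\}\times\Delta_2$ for some $r_3\in(r,2r)$. The parts of this set where $\re\eta>0$ and where $\re\eta<0$ are connected. On each of them the sum agrees with $\Phi$ near $(0,\omega_0)$, hence everywhere.
\end{proof}

\begin{Lem}\label{twolines}
Let $\eta_0\in i\RR$, and let $f$ satisfy $|f(\eta)|\le C/|\re\eta|$ off the imaginary axis.
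\begin{enumerate}
\item If $f$ is holomorphic near the disc $|\eta-\eta_0|\le r$, then $|f|\le3C/r$ for $|\eta-\eta_0|\le r/2$.
\item If $f$ is holomorphic in a punctured neighborhood of $\eta_0$, it has at most a simple pole at $\eta_0$.
\end{enumerate}
\end{Lem}

\begin{proof}
We may take $\eta_0=0$. On $|\eta|=r$ we have $|r^2+\eta^2|=2r|\re\eta|$. The maximum principle gives $|(r^2+\eta^2)f|\le2rC$ in the disc, and (1) follows.

For (2), let $\eta$ be small. If $|\re\eta|\ge|\eta|/4$, then $|f(\eta)|\le4C/|\eta|$. Otherwise, apply (1) to the disc with center $i\im\eta$ and radius $|\eta|/2$, which avoids $0$. This gives $|f(\eta)|\le6C/|\eta|$.
\end{proof}

\end{document}
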